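# Nucleation and growth for a crystal surface below the roughening temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the discrete Gaussian surface over $\mathbb Z^2$, evolving by the Metropolis dynamics under a driving field $h>0$. At every temperature at which the surface is smooth, we prove that its speed of growth satisfies
$$\lim_{h\downarrow0}h\ln v(h)=-\frac{|W|}{3},$$
where $|W|$ is the area of the Wulff shape of the step free energy. This is the polynuclear growth law of classical crystal growth theory.

## 1. Introduction

We study how fast a flat crystal surface advances when the temperature is fixed and the driving field tends to zero. Section 1.1 presents the predicted law and the earlier work. Section 1.2 describes the obstacles to a proof. The results are in Section 1.3 and the plan of the argument is in Section 1.4.

### 1.1. Background

Below the roughening temperature, a face of a perfect crystal has no long steps to which atoms can attach, so it must create them [4]. Let $W$ be the Wulff shape of the step free energy. An island of height one and shape $rW$ has free energy $2|W|r-h|W|r^2$, whose maximum over $r$ is $|W|/h$. Supercritical islands should therefore appear at rate $e^{-|W|/h}$ per site and then spread at a speed which is not exponentially small. A layer is complete after a time $t$ such that $t^3e^{-|W|/h}\approx1$. Inverting this time, we get
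$$v(h)\approx\exp\Big(-\frac{|W|}{3h}\Big).\tag{1.1}$$
This law is a basic prediction of the theory of crystal growth; see [23, 25].

The closest rigorous results concern the Ising model. Schonmann and Shlosman [24] obtained the Wulff barrier and the factor $1/3$ for the relaxation time in two dimensions, where a single transition takes place between two phases. Cerf and Manzo [6], following Dehghanpour and Schonmann [8], treated every dimension at fixed field and vanishing temperature. Their key idea is that the speed of a facet is the inverse of the relaxation time of a system of lower dimension, and that this can be proved by cutting the direction of growth into slabs. Their interfaces and their times are of exponential size.

For the solid-on-solid surface above a wall at low temperature, exponential time scales for the creation of layers were found in [5, 14], without sharp constants. Wulff shapes for the discrete Gaussian surface are known in equilibrium at low temperature [7]. We know of no proof of (1.1) for a lattice surface at any fixed temperature. We prove it here in the whole smooth phase, for the infinite surface and in infinite time.

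### 1.2. Three major problems

*Cost of a step.* Near the roughening temperature, Peierls estimates and cluster expansions are unavailable. We describe the steps by the loops of a dual spin model, and we localize with a cluster representation.

*No extremal phase.* In [6, 24] the growing phase can be compared with the largest configuration. Here each layer lies between two others and is itself metastable. We compare the process with a stationary process at zero field, shifted by an integer.

*Infinite time.* Every rare defect eventually occurs, and could pin the surface or push it ahead. We need failure probabilities which are negligible on every scale $e^{k/h}$.

### 1.3. Main results

A configuration is a function $\phi:\mathbb Z^2\to\mathbb Z$, with formal Hamiltonian
$$\mathcal H(\phi)=\beta\sum_{x\sim y}(\phi(x)-\phi(y))^2-h\sum_x\phi(x).$$
A move $\phi\to\phi'=\phi\pm1_x$ occurs at rate $\min(1,e^{\mathcal H(\phi)-\mathcal H(\phi')})$. Let $(\phi_t)$ be the process started from $0$. The surface is *smooth* if, at $h=0$, the equilibrium variance of $\phi(0)$ in a box with zero boundary condition stays bounded as the box grows. The smooth phase begins at a roughening point $\beta_R\in(0,\infty)$ [1, 13].

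The rotated gradient of $\phi$ is a divergence-free integer flow on the dual lattice. A step from $y$ to $z$ corresponds to a flow with a unit source at $y$ and a unit sink at $z$. For a finite subgraph $\Gamma$ of the dual lattice, let $Z_\Gamma(y,z)$ be the sum of $\exp(-\beta\sum_e n_e^2)$ over such flows $n$. Set $G_\Gamma(y,z)=Z_\Gamma(y,z)/Z_\Gamma(y,y)$. This is the two-point function of the Villain model. Even with edge-dependent couplings,
$$G_\Gamma\text{ increases with }\Gamma,\qquad G_\Gamma(y,z')\ge G_\Gamma(y,z)\,G_\Gamma(z,z').\tag{1.2}$$
These inequalities hold for the XY model [10, 15], of which the Villain model is a limit [1]. Let $G(z-y)$ be the infinite volume limit. The step free energy and its Wulff shape are
$$\tau(x)=-\lim_{k\to\infty}\frac1k\ln G(kx),\qquad W=\{a\in\mathbb R^2:\ a\cdot x\le\tau(x)\ \ \forall x\in\mathbb Z^2\}.$$
Lammers [18, Theorem 2] proved that the surface is smooth exactly when $G$ decays exponentially, that is, when $|W|>0$.

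**Theorem 1.1.** *For all $\beta,h>0$, the ratio $\phi_t(0)/t$ converges almost surely to a constant $v(h)$. If the surface is smooth at $\beta$, then*
$$\lim_{h\downarrow0}h\ln v(h)=-|W|/3 .$$

From now on $\beta$ is fixed in the smooth phase and $L=1/h$. As in [6], a probability is called SES (superexponentially small) if it is $O(e^{-kL})$ for every $k$. Theorem 1.1 will follow from a statement in finite time.

**Theorem 1.2.** *Let $\lambda>0$.*

- *If $\lambda<|W|/3$ and $T=e^{\lambda L}$, then $\mathbb P(\phi_T(0)>L^5)$ is SES.*
- *If $\lambda>|W|/3$, there is a deterministic $T\in[L^2,e^{\lambda L}]$ such that $\mathbb P(\phi_T(0)<1)$ is SES.*

### 1.4. Strategy of the proof

We carry the scheme of [6] over to fixed temperature. For the upper bound (Section 6), a restricted ensemble shows that a slab is unlikely to be crossed before the relaxation time of one layer. Stacking slabs makes this estimate SES. For the lower bound (Section 7), we use attractivity and reversibility to build an infection process. Islands are enlarged through thin Wulff annuli, as in [2, 24], and we select the updates by censoring, as in [5].

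Section 2 contains general facts on the dynamics. Sections 3 to 5 contain the equilibrium estimates. The main one, Proposition 5.3, shows that away from its edge an island is a flat surface lifted by one unit.

We write $|x|$ for the supremum norm and $Q_R=[-R,R]^2\cap\mathbb Z^2$. The constants $c,C$ depend only on $\beta$ and on fixed parameters. A quantity depending on a scale $r$ (or $L$) is *negligible* if it is $O(r^{-k})$ for every $k$. We fix $\varepsilon\in(0,1/10)$.

## 2. The Metropolis dynamics

We describe the basic coupling, reduce Theorem 1.1 to Theorem 1.2, and recall the censoring inequality.

### 2.1. Graphical construction

We allow site-dependent fields $g$. Let $\mu^\xi_{D,g}$ be the Gibbs measure in a finite set $D$ with boundary condition $\xi$. We omit $\xi$ or $g$ when it vanishes. This measure is stochastically increasing in $\xi$ and in $g$.

Each site carries two Poisson clocks of rate one with uniform marks, one for upward moves and one for downward moves. The resulting coupling is monotone in the initial condition, the boundary condition and the field. It commutes with the addition of an integer to all heights. By counting chronological paths, $\phi_t(0)$ depends only on the data in $Q_{100t}$, except with probability $Ce^{-t}$.

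### 2.2. Existence of the speed

**Lemma 2.1.** *The limit $v(h)$ exists, and $|\mathbb E\phi_t(0)-v(h)t|\le Ct^{3/5}$ for $t\ge2$, uniformly in $h$.*

*Proof.* Set $e_t=\mathbb E\phi_t(0)$. Restrict the process to $Q_{100t}$ and cut $[0,t]$ into $\lceil t\rceil$ equal intervals. Condition on the event, whose complement is negligible, that no site rings more than $\ln^2t$ times in one interval. The intervals remain independent. Resampling one of them changes the heights at its end by at most $2\ln^2t$. By the properties of the coupling, it changes $\phi_t(0)$ by no more. The bounded differences inequality gives
$$\mathbb P(|\phi_t(0)-e_t|>t^{3/5})\le Ct^{-10}.\tag{2.1}$$
Here and below, exceptional events do not affect expectations, because $|\phi_t(0)|$ is at most the number of rings at $0$.

Apply (2.1) at all sites of $Q_{100t}$ and restart from flat configurations. This gives $|e_{t+s}-e_t-e_s|\le Ct^{3/5}$ for $s\le t$. Repeated halving yields $|e_{kt}-ke_t|\le Ckt^{3/5}$ for all $k\ge1$. Hence every limit point of $e_s/s$ is within $Ct^{-2/5}$ of $e_t/t$, so $e_s/s$ converges at the stated rate. Almost sure convergence follows from (2.1). ∎

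*Proof of Theorem 1.1 from Theorem 1.2.* Let $k=\lceil T^2\rceil$. We apply Theorem 1.2 on $k$ consecutive time intervals, at all sites of a box whose radius shrinks by $100T$ each time. The number of events is exponential in $L$. Up to a SES event, we get $\phi_{kT}(0)\le kL^5$ in the first case and $\phi_{kT}(0)\ge k$ in the second. Lemma 2.1 then gives $v(h)\le2L^5/T$ and $v(h)\ge1/(2T)$, respectively. ∎

### 2.3. Censoring

The next lemma is the inequality of Peres and Winkler [22]; see also [11].

**Lemma 2.2.** *Consider the dynamics in a finite set, with Gibbs measure $\pi$. Suppose that the initial law has a nonincreasing density with respect to $\pi$. If we suppress a deterministic set of the moves "$\phi(x):k\leftrightarrow k+1$" during deterministic time intervals, then the law at any given time is stochastically lowered.*

*Proof.* On one interval, write the generator as $\mathcal L=\mathcal L_1+\mathcal L_2$, where $\mathcal L_2$ is the suppressed part. The semigroups of $\mathcal L$ and $\mathcal L_1$ are reversible and preserve monotone functions. Let $f$ be a nonincreasing density and let $F$ be bounded and increasing. Put $f_s=e^{s\mathcal L}f$ and $F_s=e^{(t-s)\mathcal L_1}F$. The derivative of $\pi(f_sF_s)$ is $\pi(f_s\mathcal L_2F_s)$. This is minus the Dirichlet form of a nonincreasing function and an increasing one, so it is nonnegative. We conclude by induction over the intervals. ∎

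## 3. The clusters

We use the cluster representation of [19, 20], and we check that its properties survive in a nonnegative field.

A *domain* is a finite set $D$ whose outgoing edges carry couplings $\beta_e\ge\beta$, equal to $\beta$ unless stated otherwise. We write $D\le D'$ if $D\subset D'$ and the couplings of $D$ are at least those of $D'$. Given $\phi$, each edge $xy$ is open independently with probability $1-\exp(-4\beta(\phi(x)\phi(y))^+)$. We call this percolation $\omega$. The same rule applied to $\phi-k$ defines the *$k$-open* edges. Let $C_x$ be the cluster of $x$, and set
$$V(C)=\sum_{x\in C}|\phi(x)|,\qquad Y(C)=\sum_{x\in C}g(x)|\phi(x)|.$$

**Lemma 3.1.** *Let $g\ge0$. Under $\mu_{D,g}$ the following hold.*

(i) *Given $(|\phi|,\omega)$, the signs of the clusters are independent, with weights $e^{\pm Y(C)}$. The law of $(|\phi|,\omega)$ has density proportional to $\prod_C\cosh Y(C)$ with respect to its law under $\mu_D$.*

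(ii) *Reveal the clusters meeting a set $I$, with their heights. Given some further auxiliary variables, the rest has law $\mu_{D',g}$ for a domain $D'\le D$. We call this exploring $I$.*

(iii) *The pair $(|\phi|,\omega)$ is stochastically increasing in $D$, and $|\phi|$ is positively associated.*

*Proof.* A closed edge with heights $a,b$ has weight $e^{-\beta(|a|+|b|)^2}$. An open edge forces equal signs, and otherwise its weight depends only on $|a|,|b|$. This proves (i).

The function $t\mapsto e^{-2\beta|a|\sqrt t}$ is the Laplace transform of a law on $[0,\infty)$. So the weight of a closed edge between a revealed height $a$ and an unrevealed height $b$ is a mixture, over $\chi\ge0$, of $e^{-\beta a^2}e^{-(\beta+\chi)b^2}$. Revealing the variables $\chi$ proves (ii).

Up to one-site factors, the weight of $a=|\phi|$ is the Ising partition function with couplings $2\beta a(x)a(y)$ and fields $g(x)a(x)$. By the Griffiths inequalities, its logarithmic derivative in $a(x)$ increases with $a$. Thus the FKG lattice condition holds. Passing to a smaller domain multiplies this weight by a nonincreasing function, and so lowers $a$. Given $a$, the law of $\omega$ is a random cluster measure which increases with $a$. ∎

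Exploring the clusters one after the other, we obtain for any $F\ge0$
$$\mu_D\Big(\prod_C(1+F(C))\Big)\le\Big(1+\sup_{D'\le D,\,x}\mu_{D'}(F(C_x))\Big)^{|D|}.\tag{3.1}$$

**Lemma 3.2.** *Let $\Lambda$ be a box, let $g\ge0$, and let $D\le\Lambda$ have coupling $\beta$ on the edges leaving $\Lambda$. Let $U\subset D$ be at distance at least $3m$ from $\Lambda\setminus D$. The total variation distance between $\mu_{D,g}$ and $\mu_{\Lambda,g}$ on $U$ is at most $C(m^2|U|)^3p$, where $p=\max_x\mu_{\Lambda,g}(V(C_x)\ge m)$.*

*Proof.* Let $U'$ be the $m$-neighbourhood of $U$ in $\Lambda$. Under $\mu_{\Lambda,g}$, explore $\Lambda\setminus D$ and its neighbours. The exploration reaches $U'$ with probability at most $|U'|p$. By (ii) and (iii), the two probabilities of an increasing event of $(|\phi|,\omega)$ in $U'$ differ by at most $|U'|p$. Apply this to the events $\{|\phi(x)|\ge k\}$, $k\le m$, and $\{e\text{ is open}\}$. In a monotone coupling, the clusters meeting $U$ and their absolute heights then coincide, up to the stated error. By (i), we can give them the same signs. ∎

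## 4. The skeletons

This section gives the cost of a family of steps. Skeletons go back to [9]. We extract them from the loops of [3], which were applied to height functions in [10, 18].

Let $r$ be large and $\Lambda=Q_{Kr}$, with $K$ fixed. Let $\ell$ be an integer in $[r^{1/11},r^{1/9}]$, and set
$$W_\ell=\{a:\ G(x)e^{a\cdot x}\le1\text{ for all }|x|\le\ell\}.$$
This convex polygon has the lattice symmetries and at most $9\ell^2$ sides. By (1.2), $W\subset W_\ell\subset[-\beta,\beta]^2$ and $W_\ell\downarrow W$. Let $\tau_\ell$ be its support function. We have $G(x)\le e^{-\tau_\ell(x)}$ for $|x|\le\ell$, and each side is parallel to such an $x$ for which equality holds.

A *skeleton* $\mathcal S$ is a finite family of closed oriented polygons with vertices in the dual graph of $\Lambda$. Each polygon has at least two edges, all of norm $\ell$ except the last, which may be shorter. Let $|\mathcal S|$ be the number of vertices, $\mathcal T(\mathcal S)\ge c\ell|\mathcal S|$ the total $\tau_\ell$-length, and $u_{\mathcal S}$ the total winding number. In integrals, $\phi$ is constant on unit squares.

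**Proposition 4.1.** *We can couple $\phi\sim\mu_\Lambda$ with a skeleton $\mathcal S$ and an event $\Omega$, with $\mathbb P(\Omega^c)\le e^{-r^2}$, so that the following hold.*

(a) *For every skeleton $\mathcal S_1$, $\ \mathbb P(\Omega,\ \mathcal S_1\subset\mathcal S)\le r^{C|\mathcal S_1|}e^{-\mathcal T(\mathcal S_1)}$.*

(b) *Let $k\in\{0,1\}$ and $m\ge r^{1/2}$. Let $O\subset\Lambda$ be at distance at least $2\ell$ from $\mathcal S_1$, with $u_{\mathcal S_1}=k$ on $O$. If we also require a $k$-open path of diameter at least $m$ in $O$, the bound in (a) gains a factor $e^{-cm}$.*

(c) *For every $f:\mathbb R^2\to[-1,1]$, $\ \mathbb P(|\int f(\phi-u_{\mathcal S})|\ge r^{1.9})\le\exp(-r^{1.01})$.*

There are at most $r^{Cn}$ skeletons with $n$ vertices, and $r^{-0.08}\ell\gg\ln r$. So (a) implies
$$\mathbb P(\Omega,\ \mathcal T(\mathcal S)\ge t)\le\exp(-(1-r^{-0.08})t).\tag{4.1}$$

*Proof. Step 1: Approximation by an XY model.* Let $N=\lceil r^{20}\rceil$ and $J=N/(2\beta)$. Take the graph dual to the edges touching $\Lambda$, and subdivide each edge into $N$ edges with XY coupling $J$. The partition function $Z$ is the sum of
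$$\mathsf w(\mathbf m)=\prod_{(i,j)}(J/2)^{\mathbf m_{ij}}/\mathbf m_{ij}!$$
over the configurations $\mathbf m$ of arrows in which each vertex $i$ has the same number $d_i$ of incoming and outgoing arrows. Sample $\mathbf m$ with these weights, and match incoming with outgoing arrows uniformly at each vertex. This produces loops, with law $\mathbb P_N$. Given the unoriented loops, their orientations are independent and uniform. The sum $\phi$ of their winding numbers is a height function in which a gradient $n$ has weight $\mathsf b(n)=(I_n(J)/I_0(J))^N$, where $I_n$ is the modified Bessel function.

The ratio $I_n(J)/I_0(J)$ is the mean of $\cos n\vartheta$ under the weight $e^{J\cos\vartheta}$. A Taylor expansion gives $\ln\mathsf b(n)=-\beta n^2+O(r^{-4})$ for $|n|\le r^4$. Since $\mathsf b$ is log-concave, the flows exceeding $r^2$ on some edge have total weight at most $e^{-r^3}$ in both models. We draw two conclusions.

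- The XY correlation of dual vertices $y,z$ with $|y-z|\le\ell$ is at most $2e^{-\tau_\ell(z-y)}$.
- On $\{\max|\nabla\phi|\le r^2\}$, the two laws of $\phi$ have ratio $1+o(1)$. This remains true jointly with the $k$-open edges if, under $\mathbb P_N$, an edge with heights $k+a,k+b$ is closed with probability $\mathsf b(|a|+|b|)/\mathsf b(a-b)$.

We sample $\phi$ from $\mu_\Lambda$ and the loops from $\mathbb P_N(\cdot\mid\phi)$. It then suffices to work under $\mathbb P_N$. Let $\#$ be the number of arrows, and put $\Omega=\{\max|\nabla\phi|\le r^2,\ \#\le N^3\}$. For any couplings at most $J$, the mean of $e^{\#}$ is a ratio of XY partition functions, bounded by $e^{Cr^2N^2}$. This controls $\Omega^c$.

A loop is *large* if it visits two dual vertices at distance at least $2\ell$. Root it at a dual vertex, and mark successively the first visit at distance $\ell$ from the previous mark. The marks of the large loops form $\mathcal S$.

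*Step 2: Summing over a walk.* This step is in the spirit of [3, 12]. For integers $k=(k_i)\ge0$ and $F\ge0$, set
$$Z[k,F]=\sum_{\mathbf m}\mathsf w(\mathbf m)F(\mathbf m)\prod_i\frac{d_i!}{(d_i+k_i)!}.$$
For a walk $\gamma$, let $\mathsf w(\gamma)$ be the product of the factors $J/2$ along it, and let $k^\gamma$ count its visits, both ends included. Expand the XY correlation in arrows, add an incoming arrow at $y$ and an outgoing arrow at $z$, and match uniformly. Summing over the walk which joins the two added arrows, we get
$$\sum_{\gamma:y\to z}\mathsf w(\gamma)Z[k^\gamma,1]=Z\,\langle\cos(\vartheta_y-\vartheta_z)\rangle .\tag{4.2}$$

Next, $d!/(d+k)!=\int_0^1s^d\alpha_k(ds)$, where $\alpha_0=\delta_1$ and $\alpha_k(ds)=(1-s)^{k-1}ds/(k-1)!$. A factor $\prod_is_i^{d_i}$ replaces $J$ by the smaller couplings $J\sqrt{s_is_j}$. Therefore
$$Z[k,F]\le Z[k,1]\,\sup_{J'}\mathbb E_{J'}F,\tag{4.3}$$
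where $J'\le J$ equals $J$ away from the support of $k$. We also have
$$\frac{d!}{(d+k+k^\gamma)!}=\frac{d!}{(d+k^\gamma)!}\int s^{d+k^\gamma}\alpha_k(ds).$$
Apply (4.2) with the smaller couplings, drop a factor $\sqrt{s_ys_z}\le1$, and use Ginibre's inequality. For $|y-z|\le\ell$, we obtain
$$\sum_{\gamma:y\to z}\mathsf w(\gamma)Z[k+k^\gamma,1]\le2e^{-\tau_\ell(z-y)}Z[k,1].\tag{4.4}$$

*Step 3: Proof of (a) and (b).* Fix rooted closed walks with total visit counts $k$, and let $F$ be a function of the other arrows. The mean of $F$ on the event that distinct loops trace these walks is at most the product of their weights times $Z[k,F]/Z$. Cutting the walks at their marks adds one visit per mark. On $\Omega$, this costs at most a factor $2N^3$ per mark. We apply (4.3), then (4.4) once for each piece, and obtain the bound
$$(4N^3)^{|\mathcal S_1|}e^{-\mathcal T(\mathcal S_1)}\sup_{J'}\mathbb E_{J'}F.$$
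With $F=1$ this is (a). The argument, and hence (4.1), holds for all couplings at most $J$ on $\{\#\le N^3\}$.

In (b), the height function of the other arrows equals $\phi-k$ on $O$, and $J'=J$ there. Let $F$ be the conditional probability of the open path. Under $J'$ the edge weights are even and nonincreasing in $|n|$, so the rule of Step 1 defines clusters with independent uniform signs. Thus, for $|x-y|\ge m$,
$$\mathbb P_{J'}(x\leftrightarrow y)\le\mathbb E_{J'}(\phi(x)\phi(y))=\mathbb E_{J'}\sum_{\gamma}u_\gamma(x)u_\gamma(y),$$
where $u_\gamma$ is the winding number of the loop $\gamma$. The sum is at most $\#^2$, and it vanishes unless some loop has diameter at least $m$. By (4.1), its mean is at most $e^{-cm}$. Summing over $x,y$ proves (b).

*Step 4: Proof of (c).* Write $\phi=\phi^{\rm l}+\phi^{\rm s}$, separating the large loops from the others. Then $\phi'=\phi^{\rm l}-\phi^{\rm s}$ has the law of $\phi$, and $\phi^{\rm l}=(\phi+\phi')/2$. Gaussian domination (see [1]) states that
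$$\mu_\Lambda\big(e^{\sum b_e\nabla_e\phi}\big)\le e^{\sum b_e^2/4\beta}.\tag{4.5}$$
Summing over $b\in\{-1,0,1\}^{\rm edges}$, we see that $\Xi(\phi)=\sum_e(|\nabla_e\phi|-\ln^2r)^+$ satisfies $\mu_\Lambda(e^\Xi)\le2$. We may thus assume that $\mathcal T(\mathcal S)$, $\Xi(\phi)$ and $\Xi(\phi')$ are at most $r^{1.02}$. The function $\phi^{\rm l}-u_{\mathcal S}$ is supported within distance $2\ell$ of the marks. The area of its support and its total variation are then at most $r^{1.14}$. By the Sobolev inequality, its $L^1$ norm is at most $r^{1.72}$.

For the other loops, the Poincaré inequality gives $\|u_\gamma\|_1\le C\ell^2\|\nabla u_\gamma\|_2$. The sum $\sum_\gamma\|\nabla u_\gamma\|_2^2$ is the conditional mean of $\|\nabla\phi\|_2^2$ given the unoriented loops. By the Paley–Zygmund inequality, $\|\nabla\phi\|_2^2$ is at least half this mean with conditional probability at least $1/12$. Since $\mu_\Lambda(e^{\beta\|\nabla\phi\|_2^2/2})\le e^{Cr^2}$, the sum is at most $Cr^2$, except with probability $e^{-r^2}$. In that case $\sum\|u_\gamma\|_1^2\le r^{2.45}$ over the small loops, and Hoeffding's inequality for the orientations completes the proof. ∎

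**Corollary 4.2.** *For each $\varepsilon'>0$, uniformly over all domains $D$ and sites $x$,*
$$\mu_D(\operatorname{diam}C_x\ge m)\le Ce^{-cm},\qquad\mu_D(V(C_x)\ge V)\le Ce^{-2(1-\varepsilon')\sqrt{|W|V}}.$$

*Proof.* Let $B$ be an increasing property of $C_x$. Exploring the complement of $x+Q_R$ gives $\mu_D(B,\ \operatorname{diam}C_x\le R)\le\mu_{x+Q_R}(B)$. Taking $R=m$ and $\mathcal S_1=\varnothing$ in (b), we bound the probability that the diameter equals $m$. This proves the first estimate.

For the second, take $r=\sqrt V$ and $R=Kr$, with $K$ so large that larger diameters can be ignored. By the independence of the signs, $\mu_\Lambda(V(C_0)\ge V)\le4\mu_\Lambda(\int\phi\ge V)$. The Wulff inequality, applied to each level set, gives $\int|u_{\mathcal S}|\le\mathcal T(\mathcal S)^2/(4|W|)$. We conclude with (c) and (4.1). ∎

It follows that $\mu_{Q_R}$ converges to a translation invariant Gibbs measure $\mu$. It satisfies Corollary 4.2, and Lemma 3.2 holds with $\mu$ in place of $\mu_\Lambda$.

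## 5. An island in a field

We now describe an island held in place by a field just strong enough to prevent it from shrinking. We keep the setting of Section 4, with $K\ge4\beta$. Put $S(s)=sW_\ell$ and $s_0^2=(1-\varepsilon)/(1+\varepsilon)$, and define
$$g=\frac{1+\varepsilon}{r}1_{S(r)},\qquad q=\frac{1+\varepsilon}{r}1_{S(s_0r)},\qquad\Phi=\int q=(1-\varepsilon)|W_\ell|r .$$
Such functions act as fields through their integrals over unit squares. We call $S(s_0r)$ the *core*. For a small constant $\delta>0$, set
$$X=\int g\phi,\qquad\mathcal E=\Big\{\int q\phi\ge\Phi-\delta r\Big\},\qquad\rho=\mu_{\Lambda,g}(\,\cdot\mid\mathcal E).$$

### 5.1. Two isoperimetric inequalities

We use the classical calibration method. Let $\|x\|$ be the gauge of $W_\ell$, let $s=\|x\|/r$, and let $\theta\ge0$ be Lipschitz with $\theta(0)=0$. The vector $\theta(s)x/\|x\|$ lies in $\theta(s)W_\ell$, and this vector field has divergence $(s\theta)'/(rs)$. By Green's formula, every skeleton satisfies
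$$\int\frac{(s\theta)'}{rs}\,u_{\mathcal S}\le\int_{\mathcal S}\theta\,d\mathcal T .$$
With $\theta=\min(s,1/s)$ we get
$$\int gu_{\mathcal S}\le0.55\,\mathcal T(\mathcal S).\tag{5.1}$$
Take next $\theta=(1+\varepsilon)s$ on $[0,s_0]$, $\theta=\frac{(1+\varepsilon)s}2+\frac{1-\varepsilon}{2s}$ on $[s_0,1]$, and $\theta=1/s$ beyond. Then $1-\theta\ge c\min(1,|s-1|)$, and the divergence is $g+q$. Hence
$$\mathcal T(\mathcal S)-\int gu_{\mathcal S}\ge\int qu_{\mathcal S}+\sigma,\qquad\text{where }\sigma=\int_{\mathcal S}(1-\theta)\,d\mathcal T.\tag{5.2}$$

### 5.2. The flat surface

**Lemma 5.1.** *For $D\le\Lambda$ and $0\le f\le g$, we have $\mu_D(\exp(\pm\frac32\int f\phi))\le C$. Consequently, by Hölder's inequality, $\mu_D$ and $\mu_{D,f}$ have the same negligible events.*

*Proof.* By (5.1), (4.1) and Proposition 4.1(c), $\mu_\Lambda(X\ge y)\le e^{-1.8y}$ for $r^{0.95}\le y\le r^{1.005}$.

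To reach larger $y$, we use the discrete Prékopa–Leindler inequality [16, 17]. It states that if nonnegative functions on $\mathbb Z^\Lambda$ satisfy $F_1(\phi)F_2(\phi')\le F_3(\lfloor\frac{\phi+\phi'}2\rfloor)F_4(\lceil\frac{\phi+\phi'}2\rceil)$, then $\sum F_1\sum F_2\le\sum F_3\sum F_4$. On each edge, the gradients of the two rounded midpoints have the same sum as those of $\phi,\phi'$, and they differ by at most one. So their total energy is no larger. Since $\mu_\Lambda(X\ge0)\ge1/2$, we obtain
$$\mu_\Lambda\Big(X\ge2y+2\int g\Big)\le2\mu_\Lambda(X\ge y)^2 .$$
As $\int g\le Cr$, iteration gives $\mu_\Lambda(X\ge y)\le e^{-1.7y}$ for all $y\ge r^{0.95}$.

By Lemma 3.1, $\mu_D(Y(C_x)\ge y)\le4\mu_\Lambda(X\ge y)$. By Corollary 4.2, this probability is also at most $Ce^{-c\sqrt{ry}}$. Use the second bound below $r^{0.95}$ and the first above. We get $\mu_D(\cosh(\frac32Y(C_x))-1)\le C/r^2$, and (3.1) concludes. ∎

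### 5.3. The cost of the island

**Lemma 5.2.** $\mu_\Lambda(e^X;\mathcal E)\ge\exp(-\Phi-Cr^{1/2})$.

*Proof.* Let $m=r^{1/2}$. Explore $S(r-2m)$ and $\Lambda\setminus S(r+2m)$. Up to a negligible event, the remaining domain $D$ contains $S(r+m)\setminus S(r-m)$; we then call the outcome good. Let $Z_D$ be the partition function of $D$, and let $Z_D^{1,0}$ be the one with boundary heights $1$ inside and $0$ outside.

Consider also the exploration which uses $1$-open edges in the inner part. Lifting the inner part of a good outcome by one unit gives an outcome of this second exploration. The lift is injective and multiplies the probability by $Z^{1,0}_D/Z_D$. By monotonicity in the boundary condition, every increasing $F\ge0$ satisfies
$$\mu_\Lambda(F)\ge\inf_D\frac{Z^{1,0}_D}{Z_D}\;\mu_\Lambda\big(F(\phi+1_{S(r-2m)});\ \text{good}\big).$$
For $F=e^X1_{\mathcal E}$, Lemma 5.1 bounds the last factor below by $\exp(\int g-Cm)$. Since $\int g+\Phi=2|W_\ell|r$, it remains to prove
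$$Z_D^{1,0}/Z_D\ge\exp(-2|W_\ell|r-Cm).\tag{5.3}$$

Remove from $D$ its sites on the positive horizontal axis, and call the result $D'$. By Lemma 3.1(iii), $Z_{D'}/Z_D\ge\mu(\phi(0)=0)^{Cm}$. Let $\Gamma$ be dual to the edges touching $D'$. The complement of $D'$ is connected, so $Z_{D'}$ is the sum over the divergence-free flows on $\Gamma$. Let $y,z$ be adjacent dual vertices on opposite sides of the removed segment, next to $\partial S(r)$. A flow from $y$ to $z$ in $\Gamma$, closed by one unit along $zy$, is the gradient of a configuration counted in $Z_D^{1,0}$, for the right choice of orientation. Thus $Z^{1,0}_D\ge e^{-\beta}G_\Gamma(y,z)Z_{D'}$.

Join $y$ to $z$ by going around $\partial S(r)$. Along each side, use jumps $x$ parallel to it with $|x|\le\ell$ and $G(x)=e^{-\tau_\ell(x)}$. Near the corners, and within distance $m$ of the removed segment, use unit jumps. There are $O(\ell^3+m)$ unit jumps, each contributing at least $e^{-\beta}$ in (1.2).

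Each other jump lies at the centre of a box $Q\subset D'$ of radius $cm$. Its correlation in the dual graph of $Q$ is $\mu_Q(\exp(-\beta\sum_e(1+2\nabla_e\phi)))$, where the sum is along a dual path with at most $2\ell$ edges. By (4.5), this observable has second moment at most $e^{C\ell}$. By Lemma 3.2 and Corollary 4.2, the correlation is within $\exp(C\ell-cr^{1/4})$ of $G(x)\ge e^{-2\beta\ell}$. It is therefore at least $(1-1/r)G(x)$. The $\tau_\ell$-length of $\partial S(r)$ is $2|W_\ell|r$, so (1.2) gives (5.3). ∎

### 5.4. The shape of the island

**Proposition 5.3.** *Let $w=r^{0.99}$. We can couple $\hat\psi\sim\mu_{\Lambda,g}$ and $\hat\phi\sim\rho$ so that, up to a negligible event,*
$$\hat\psi+1_{S(r-w)}\le\hat\phi\le\hat\psi+1_{S(r+w)}.$$

*Proof.* By Lemma 5.2, we may discard any event $B$ with $\mu_\Lambda(e^X;\mathcal E\cap B)\le\exp(-\Phi-r^{0.9})$. We write $u=u_{\mathcal S}$ and $\mathcal T=\mathcal T(\mathcal S)$.

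*Step 1: The skeleton is almost optimal.* By Lemma 5.1 and Hölder's inequality, we may discard events of $\mu_\Lambda$-probability at most $e^{-4\Phi}$. We may thus assume that $\Omega$ holds, that $\mathcal T\le Cr$, and that $|\int g(\phi-u)|$ and $|\int q(\phi-u)|$ are at most $2r^{0.9}$. The sum of $r^{C|\mathcal S|}$ over the skeletons with $\mathcal T\le Cr$ is at most $\exp(r^{0.92})$. By Proposition 4.1(a), we may also assume $\mathcal T-\int gu\le\Phi+r^{0.95}$. On $\mathcal E$, inequality (5.2) then gives
$$\Phi-2\delta r\le\int qu\le\Phi+r^{0.95}-\sigma.\tag{5.4}$$

*Step 2: The skeleton follows $\partial S(r)$.* By (5.4), $\sigma\le3\delta r$. The length of $\mathcal S$ in the core is at most $C\sigma$. Let the integer $k$ be a median of $u$ in the core. The relative isoperimetric inequality, applied to each level set, gives $|\int qu-k\Phi|\le C\sigma^2/r$. For $\delta$ small, this is at most $\sigma/2$, and (5.4) forces $k=1$ and $\sigma\le2r^{0.95}$.

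The length of $\mathcal S$ outside the band $\{|\|x\|-r|\le r^{0.98}\}$ is therefore at most $Cr^{0.97}$. Let $\mathcal S_1$ consist of the polygons which meet this band. They stay in the band of double width. The other polygons contribute at most $Cr^{0.94}$ to $\int qu$. Hence $u_{\mathcal S_1}$ equals $1$ on the inner side of the double band and $0$ on its outer side. Moreover, by (5.2),
$$X\le\mathcal T(\mathcal S_1)-\Phi+Cr^{0.97}.$$

*Step 3: The clusters do not cross.* Let $B$ be the event that a $1$-open path crosses $S(r-w/4)\setminus S(r-w/2)$, or that a $0$-open path crosses $S(r+w/2)\setminus S(r+w/4)$. We sum Proposition 4.1(b) over $\mathcal S_1$. The contribution of $B$ is at most $\exp(-\Phi+Cr^{0.97}-cw)$, so $\rho(B)$ is negligible.

*Step 4: The coupling.* Reveal $\phi$ on $S(r+w/4)\setminus S(r-w/4)$. Explore from this set, with $1$-open edges inwards and $0$-open edges outwards. Under $\mu_{\Lambda,g}$, the function $\phi-1_{S(r)}$ has law $\mu_{D,g}$ on the remaining domain $D$. Outside $B$, the core lies in $D$, and by Lemma 5.1 the further conditioning on $\mathcal E$ has a negligible effect.

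Lemma 3.2, Corollary 4.2 and Lemma 5.1 now give a coupling in which $\hat\phi=\hat\psi+1_{S(r)}$ off $S(r+w)\setminus S(r-w)$, up to a negligible event. In this annulus both measures have the same Gibbs specification. We resample it with the monotone coupling. ∎

## 6. The metastable regime

We prove here the first part of Theorem 1.2. Take $\varepsilon$ so small that $3\lambda<(1-2\varepsilon)|W|$. It suffices to consider the process in $\Lambda=Q_{100T}$ with zero boundary condition. Let $\pi=\mu_{\Lambda,h}$ and $V_c=\lfloor(1-\varepsilon)|W|L^2\rfloor$.

*Restricted ensemble.* Let $\mathcal R$ be the event that every cluster has volume at most $V_c$ and diameter at most $L^{6/5}$. Let $\nu$ be the law of $\phi$ under $\pi(\cdot\mid\mathcal R)$. Let $\mathcal P_x$ be the event that the clusters of $x$ and of its neighbours have total volume at least $V_c$, or that one of them has diameter at least $L^{6/5}/3$.

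**Lemma 6.1.** $\pi(\mathcal P_x\mid\mathcal R)\le\exp(-(1-2\varepsilon)|W|L)$.

*Proof.* Explore the complement of the box of radius $2L^{6/5}$ around $x$. On $\mathcal R$, this reveals none of the clusters involved in $\mathcal P_x$. We are left with $\mu_{D,h}(\cdot\mid\mathcal R)$, where $|D|\le CL^{12/5}$. Since $\mu_D(\mathcal R)\ge1/2$, Lemma 3.1(i) gives
$$\mu_{D,h}(\mathcal P_x\mid\mathcal R)\le2\mu_D\Big(\prod_C\cosh(hV(C));\ \mathcal R\cap\mathcal P_x\Big).$$
For $V\le V_c$ we have $2hV\le2\sqrt{(1-\varepsilon)|W|V}$. By Corollary 4.2, the volume $V$ of the cluster of a given site satisfies, in every domain,
$$\mathbb E(e^{2hV};V\le V_c)\le C,\qquad\mathbb E(\cosh(hV)-1;V\le V_c)\le Ch^2 .$$
Explore first the at most five clusters involved in $\mathcal P_x$. If their total volume is at least $V_c$, their factors multiply to at most $e^{-hV_c}\prod e^{2hV}$. If one of them is long, use the Cauchy–Schwarz inequality and the bound on the diameter. Treat the other clusters by (3.1). The resulting bound is
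$$C\big(e^{-hV_c}+e^{-cL^{6/5}}\big)(1+Ch^2)^{|D|},$$
and $h^2|D|\le CL^{2/5}$. ∎

**Lemma 6.2.** *Started from the constant configuration $-V_c$, the process stays below $V_c$ until time $T$ with probability at least $1/2$.*

*Proof.* Put $f(\phi)=\pi(\mathcal R\mid\phi)$. Let $\phi'=\phi\pm1_x$, and couple the two percolations so that they agree on the edges not containing $x$. We see that $f(\phi)-f(\phi')\le\pi(\mathcal R\cap\mathcal P_x\mid\phi)$. By reversibility,
$$\|\nu\mathcal L\|_1\le4\sum_x\pi(\mathcal P_x\mid\mathcal R).$$
The measure $\nu\mathcal L$ is unchanged if we stop the process when it leaves the support of $\nu$. Starting from $\nu$, it therefore leaves this support before $T$ with probability at most $T\|\nu\mathcal L\|_1\le CT^3e^{-(1-2\varepsilon)|W|L}$, which tends to $0$. On the support we have $|\phi|\le V_c$, and we conclude by monotonicity. ∎

We now cut the vertical direction into slabs. Start from $0$, and let $t_j$ be the first time at which some height equals $3jV_c$. At time $t_j$, raise the configuration to $3jV_c$ and the boundary condition to $(3j+1)V_c$. By Lemma 6.2, $t_{j+1}>t_j+T$ with conditional probability at least $1/2$. Thus $\mathbb P(t_j\le T)\le2^{-j}$. Taking $j=\lceil L^2\rceil$ proves the first part of Theorem 1.2.

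## 7. The growth regime

We prove here the second part of Theorem 1.2. We slow the dynamics down by a periodic schedule of updates. We then show that islands spread (Section 7.2) and are created at the predicted rate (Section 7.3). These two facts define an infection process (Section 7.4), which invades the layers one after another (Section 7.5).

### 7.1. The schedule

Set
$$\ell=\lfloor L^{1/10}\rfloor,\quad w=11L^{0.99},\quad\Delta=L^{0.995},\quad M=\lceil\ln^3L\rceil,\quad T_0=\exp(L^{0.999}).$$
By Corollary 4.2, a height exceeds $M/2$ in absolute value with negligible probability. Let $r_j=(j+\ln L)\Delta$ for $0\le j\le n$, where $n$ is maximal with $r_n\le10L$. Define
$$A_0=S(r_0),\qquad A_j=S(r_j+2w)\setminus S(r_{j-1}).$$
Let $g_j$ be the field of Section 5 for $r=r_j+w$. For $j\ge1$, the annulus $A_j$ is far from the corresponding core.

A *run* in $A$ is the dynamics in $A$ during a time $T_0$, with the other heights frozen. A *sweep* at $z$ consists of runs in $z+A_0,\dots,z+A_n$, in this order. Let $b=\lfloor cL\rfloor$ be such that $[-b,b]^2\subset S(L)$. Let $\kappa$ be a fixed integer such that the translates of $S(11L)$ by $\kappa b\mathbb Z^2$ are disjoint. In one *period*, we go through the cosets of $\kappa b\mathbb Z^2$ in $b\mathbb Z^2$, starting with that of the origin, and we sweep simultaneously at all points of the coset. A period lasts $e^{o(L)}$ and carries information over a distance $O(L)$.

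**Lemma 7.1.** *Let $A=A_j$ and $0\le f\le g_j$. Suppose that $|\xi|\le M$ on $A$ and its neighbours, and let $\mathcal M=\{|\phi|\le3M\text{ on }A\}$. Then $\mu^\xi_{A,f}(\mathcal M^c)$ is negligible. A run of duration at least $T_0$ from $\xi$, with field $f$, ends in an increasing event $B$ with probability at least $(1-\eta)\mu^\xi_{A,f}(B\cap\mathcal M)$, where $\eta$ is negligible.*

*Proof.* The first claim follows by comparison with the boundary conditions $\pm M$, from Corollary 4.2 and Lemma 5.1.

Lower the initial condition to $\mu^\xi_{A,f}(\cdot\mid\phi\le-M\text{ on }A)$. By comparison with the boundary condition $-2M$ at zero field, this law gives negligible mass to $\mathcal M^c$. By Lemma 2.2, we may suppress all moves except those within $[-3M,3M]$.

Order the sites of $A$ by polar angle. At most $Cr_0$ edges join an initial segment to the rest of $A$. The canonical paths which correct the heights in this order [21] show that the censored chain on $\mathcal M$ has spectral gap at least $\exp(-Cr_0M^2)$. Its smallest stationary probability is at least $e^{-L^3}$. After time $T_0$, its kernel is thus at least $(1-e^{-L})\mu^\xi_{A,f}(\cdot\mid\mathcal M)$. ∎

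### 7.2. Spreading of an island

**Lemma 7.2.** *Let $\psi\sim\mu$. Using the same clocks, apply some runs to $\psi$ with zero field, and to $\psi+1_S$ with field $g$. Call the results $\psi'$ and $\phi'$. Up to a negligible event, $\phi'\ge\psi'+1_{S'}$ in each of the following cases.*

(i) *There is one run in $A_j$, $j\ge1$, of any duration at least $T_0$, with $g=g_j$, $S=S(r_{j-1})$ and $S'=S(r_j)$.*

(ii) *The runs form part of a period, $g$ is the field of Section 5 for $r\in\{3L,9L\}$, $S=S(r+w)$ and $S'=S(r-w)$.*

*Proof.* Outside $S'$ the inequality is automatic. For $K$ large, its failure on $S'$ depends only on the data in $Q_{Kr/2}$. By Lemmas 3.2 and 5.1, we may take $\psi\sim\mu_{\Lambda,g}$ and keep only the runs inside $\Lambda$.

We claim that the law of $\phi'$ dominates $\rho$, up to a negligible error. In case (i), Proposition 5.3 shows that $\psi+1_S$ agrees off $A_j$ with a sample of $\rho$. As $\rho$ is Gibbs in $A_j$, the claim follows from Lemma 7.1.

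In case (ii), Proposition 5.3 shows that $\psi+1_S$ dominates a sample of $\rho$. It remains to see that a run in a translate $A$ of some $A_j$ changes $\rho$ negligibly. We have $\int_Aq\le C\Delta$. Let
$$\mathcal E'=\Big\{|\phi|\le M\text{ off }A,\ \int_{A^c}q\phi\ge\Phi-\delta r/2\Big\}.$$
By Proposition 5.3 and Lemma 5.1, $\rho(\mathcal E'^c)$ is negligible. Under $\mu_{\Lambda,g}(\cdot\mid\mathcal E')$ we have $\phi\ge-2M$ on $A$, and hence $\mathcal E$ holds, up to a negligible event. So $\rho$ is negligibly close to $\mu_{\Lambda,g}(\cdot\mid\mathcal E')$, which the run preserves. The claim is proved.

Let $\hat\psi'$ be obtained from $\psi$ with the field $g$. It has law $\mu_{\Lambda,g}$, and we have $\psi'\le\hat\psi'$ and $\phi'\le\hat\psi'+1$. For $x\in S'$, the claim and Proposition 5.3 show that
$$\mathbb P(\phi'(x)<k\le\hat\psi'(x)+1)=\mathbb P(\hat\psi'(x)+1\ge k)-\mathbb P(\phi'(x)\ge k)$$
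is negligible. Summing over $x$ and $|k|\le M$, we get $\phi'=\hat\psi'+1$ on $S'$, up to a negligible event. ∎

Until the end of Section 7.5, time is counted in periods. We denote by $\phi_t$ the scheduled process with field $h$, and by $\psi_t$ the scheduled process with zero field and stationary law $\mu$. They use the same clocks. For $z\in b\mathbb Z^2$, let $\mathcal G(z,t)$ be the event that period $t+1$, applied with field $h$ to $\psi_t+1_{z+S(4L)}$, gives a result at least $\psi_{t+1}+1_{z+S(5L)}$.

**Corollary 7.3.** $\mathbb P(\mathcal G(z,t)^c)$ *is negligible.*

*Proof.* We centre the sets at $z$. All the fields below correspond to $r\ge2L$, so they are smaller than $h$. By (ii), the island contains $S(3L-w)$ when the sweep at $z$ begins. The runs with $r_j+4w\le3L$ take place inside the island and preserve it. By (i), the later runs extend it to $S(r_n)\supset S(9L+w)$. We apply (ii) again until the end of the period. ∎

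**Lemma 7.4.** *Let $k\ge1$. Suppose that $\phi_0\ge\psi_0-k$ on $Q_{CtL}$ and that $\phi_0\ge\psi_0$ on $S(4L)\cup Q_{C(k-1)L}$. If $\mathcal G(z,s)$ holds for all $s<t$ and $|z|\le CtL$, then $\phi_t\ge\psi_t$ on $Q_{tb}$.*

*Proof.* For $x\in\mathbb Z^2$, let $a_s(x)$ be the minimum of $\phi_s-\psi_s$ on $bx+S(4L)$. Let $m$ be the minimum of $a_s$ within distance $C_0$ of $x$, where the integer $C_0$ covers the range of a period. We always have $a_{s+1}(x)\ge m$. If $a_s(y)>m$ for some $|y-x|\le1$, then $\mathcal G(by,s)$ gives $a_{s+1}(x)\ge m+1$. Taking $y$ one unit closer to the origin, we obtain by induction
$$a_s(x)\ge-\min\Big(k,\Big\lceil\frac{(|x|-s)^+}{C_0+1}\Big\rceil\Big)$$
in the backward cone of dependence of $Q_{tb}\times\{t\}$. ∎

### 7.3. Nucleation

Set $H=\lceil L^3\rceil$, $t_1=\lceil L^{40}\rceil$, $t_2=\lceil L^5\rceil$ and $Q^*=Q_{L^5}$. By Corollary 4.2, $\mu(|\phi(0)|\ge H)$ is SES. Let $\mathcal G^*$ be the event that, for $t\le t_1$, all the events $\mathcal G(z,t)$ with $|z|\le L^{42}$ hold and $|\psi_t|\le M$ on $Q_{L^{42}}$. Its complement has a negligible probability $\eta$.

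*Seeds.* A configuration $\zeta$ on $Q^*$ with $|\zeta|\le M$ is *fertile* if
$$\mu(\phi=\zeta\text{ on }Q^*)\ge e^{-L^{11}},\qquad\mathbb P(\mathcal G^*\mid\psi_0=\zeta\text{ on }Q^*)\ge1-\sqrt\eta .$$
By counting and Markov's inequality, a sample of $\mu$ is fertile on $Q^*$ up to a negligible event. We say that $\phi$ has a *$k$-seed* at $z\in\kappa b\mathbb Z^2$ if $\phi(z+\cdot)\ge\zeta+k$ on $Q^*$ for some fertile $\zeta$.

Let $p=\exp(-(1+3\varepsilon)|W|L)$. Let $\mathcal N$ be the set of initial configurations for which $\phi_{t_2}$ has a $1$-seed at $0$ with probability at least $p$. This event is increasing and depends only on the heights in $Q_{L^7}$.

**Proposition 7.5.** $\mu(\mathcal N^c)$ *is negligible.*

*Proof.* Simultaneous sweeps commute, so we may perform the first sweep at $0$ before the others. Let $\mu^j$ be the law of $\psi+1_{S(r_j)}$ for $\psi\sim\mu$, and let $\mu^{-1}=\mu$. Let $B_n$ be the set of configurations, taken just after this sweep, which lead to a $1$-seed at time $t_2$ with probability at least $1/2$. By Lemma 7.2(ii) and Lemma 7.4 with $k=1$, applied to $\phi-1$, the probability $\mu^n(B_n^c)$ is negligible.

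For numbers $p_j$ chosen below, let $B_{j-1}$ be the increasing set of configurations from which the run in $A_j$ ends in $B_j$ with probability at least $p_j$. We prove
$$\mu^{j-1}(B_{j-1}^c)\le(1-1/L)^{-1}\mu^j(B_j^c)+\text{negligible}.\tag{7.1}$$

Let $j\ge1$, $A=A_j$, $f=\min(g_j,h)$ and $\gamma=(g_j-f)1_A$. Put $p_j=\exp(-\sum\gamma-3M)$. For $\xi=\psi+1_{S(r_{j-1})}$,
$$\mu^\xi_{A,f}(\phi)=\mu^\xi_{A,g_j}(\phi)\,e^{-\sum\gamma\phi}\,\mu^\xi_{A,f}\big(e^{\sum\gamma\phi}\big).\tag{7.2}$$
The last factor is at least $\mu^\psi_A(e^{\sum\gamma\phi})$. By Lemmas 3.2 and 5.1, this exceeds $e^{-M}/2$ outside a negligible set of $\psi$. Let
$$B'=B_j\cap\mathcal M\cap\Big\{\sum\gamma\phi\le\sum\gamma+M\Big\}.$$
The mean of $\mu^\xi_{A,g_j}(B'^c)$ is at most $\mu^j(B_j^c)$ plus a negligible term. For $B_j$, this is Lemma 7.2(i) with the duration sent to infinity. For $\mathcal M$, it is Lemma 7.1. For the third event, raise $\xi$ to $\psi+1$, replace the law of $\psi$ by $\mu_{\Lambda,g_j}$ as in Lemma 7.2, and use Lemma 5.1.

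By Markov's inequality, $\mu^\xi_{A,g_j}(B')\ge1/L$ outside a set of $\xi$ whose probability is bounded as in (7.1). For the remaining typical $\xi$, Lemma 7.1 and (7.2) show that the run ends in $B_j$ with probability at least $(4L)^{-1}e^{-\sum\gamma-2M}\ge p_j$.

For $j=0$, take $f=0$. Adding $1_{A_0}$ to a configuration bounded by $M$ changes its weight by a factor at least $e^{-Cr_0M}$. The same argument then proves (7.1) with $p_0=e^{-Cr_0M}$.

Since $n<L$, iterating (7.1) shows that $\mu(B_{-1}^c)$ is negligible. Finally, $|A_j|\le(2+o(1))|W|r_j\Delta$ for $j\ge1$, whence
$$-\sum_j\ln p_j\le2|W|\int_0^\infty(1+\varepsilon-hr)^+dr+o(L)=(1+\varepsilon)^2|W|L+o(L).$$
Thus $B_{-1}\subset\mathcal N$. ∎

### 7.4. The infection process

Tile the plane by square *cells* of side $\kappa b\lfloor t_1/(4\kappa)\rfloor$. A *round* consists of $t_1$ periods. A cell is *$k$-infected* if one of its sites carries a $k$-seed.

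**Proposition 7.6.** *Suppose that $\phi_0\ge k-10H$ and that a given cell is $k$-infected. After one round:*

(A) *up to a negligible event, this cell and its eight neighbours are $k$-infected, and $\phi\ge k-M$ on them;*

(B) *with probability at least $p/2$, the cell is $(k+1)$-infected.*

*Proof.* We may assume that $k=0$ and that the seed $\zeta$ is at the origin. Sample $\psi_0$ from $\mu$ conditioned to equal $\zeta$ on $Q^*$. Since $\zeta$ is fertile, $\mathcal G^*$ holds up to a negligible event. By Lemma 7.4, we then have $\phi_t\ge\psi_t\ge-M$ within distance $L^7$ of the nine cells, for $t_1-t_2\le t\le t_1$.

Each cell contains $\lceil L^{13}\rceil$ points $z$ of $\kappa b\mathbb Z^2$ at mutual distances at least $L^{25}$. Apply Lemma 3.2 to the union of the boxes of radius $L^{25}/3$ around them. Under $\mu$, the probability that no $\psi(z+\cdot)$ is both fertile and in $\mathcal N$ is at most $e^{-L^{12}}$. Conditioning on $\zeta$ multiplies probabilities by at most $e^{L^{11}}$. So, up to a negligible event, each of the nine cells contains such a point at time $t_1-t_2$ and at time $t_1$. The second time gives (A). The first time gives (B), by the Markov property. ∎

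### 7.5. Invasion

Choose $\varepsilon$ and $\lambda'<\lambda$ with $3\lambda'>(1+3\varepsilon)|W|$, and put $R=\lceil e^{\lambda'L}\rceil$. Start from $\phi_0=\psi_0\sim\mu$. Before each round, raise to $-H$ the heights which are lower. Since $\phi_t\ge\psi_t$, this has no effect in any space–time region of exponential size, up to a SES event. Initially all cells are $(-2H)$-infected, and Proposition 7.6 always applies for $-2H\le k\le6H$.

*Failures are few.* A *failure* at level $k$ is a $k$-infected cell and a round for which (A) does not hold. Given the past, failures have negligible probability, and they are independent beyond a fixed number of cells. Let $s=2\lceil L^{10}\rceil$, and call *district* any square of $s\times s$ cells. The probability that a district has at least $L^2$ failures at level $k$ during $s$ consecutive rounds is at most $(s^3\times\text{negligible})^{cL^2}$, which is SES. We exclude this for all levels, districts and times in the exponential region used below.

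*Spreading.* A district is *$k$-invaded* if its number $I$ of $k$-infected cells is at least $L^5$. In one round, $I$ decreases by at most $9L^2$. If $L^5\le I\le s^2-L^5$, the isoperimetric inequality provides at least $cL^{5/2}$ uninfected cells adjacent to infected ones, and so $I$ increases. Hence an invaded district remains invaded, and from $s^2$ rounds later on it has at most $2L^5$ uninfected cells. Its translates by $s/2$ cells are then invaded as well.

*The next layer.* A $k$-invaded district becomes $(k+1)$-invaded within $H+1$ rounds with probability at least $p/4$. Indeed, it suffices that (B) occurs and that no failure at level $k+1$ follows in the district during $H$ rounds.

Consider an array of $R\times R$ districts around the origin, and suppose that all are $k$-invaded. In $R(H+1)$ rounds, the nonadjacent districts provide $cR^3$ conditionally independent attempts. They all fail with probability at most $\exp(-cpR^3)$, which is SES. After $CRs^2$ more rounds, the whole array is $(k+1)$-invaded. Iterating over $k$, we reach a deterministic round, of order at most $L^CR$, after which the district centred at the origin has at most $2L^5$ cells that are not $6H$-infected.

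*The height at the origin.* Consider the next $\lceil L^8\rceil$ rounds. They contain $3L^5$ consecutive rounds with no failure at level $6H$ in this district. At the end of those, (A) gives $\phi\ge6H-M$ on the whole district.

Suppose that this inequality holds at a given one of the $\lceil L^8\rceil$ rounds. Up to a SES event, $\phi$ then dominates $\psi+5H-M$ on the district, for a fresh sample $\psi$ of $\mu$. The remaining rounds carry information over only $O(L^8)$ cells. Comparing with the stationary process started from $\psi$, we get $\phi(0)\ge3H$ after the last round, up to a SES event. A union bound over the given round makes this conclusion unconditional.

We return to the original process and its time scale. The scheduled process has run for a deterministic time $T=Re^{o(L)}\le e^{\lambda L}$. In a box, the zero-field Gibbs measure has density proportional to $e^{-h\sum\phi}$ with respect to the Gibbs measure with field $h$. We apply Lemma 2.2 and let the box grow. The uncensored process started from $\mu$ therefore satisfies $\phi_T(0)\ge3H$, up to a SES event. Its initial heights in $Q_{100T}$ are at most $H$, up to a SES event. So the process started from $0$ satisfies $\phi_T(0)\ge2H$, up to a SES event. This completes the proofs of Theorems 1.2 and 1.1. ∎
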